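\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\bigskip{\bf #1. }}
\newenvironment{thm}[1]{\par\medskip{\bf #1. }\slshape}{\par\medskip}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\begin{center}
{\bf\LARGE On the $L^2$-instability of parallel flows without external force, and the $L^2$-controllability of all plane flows of an ideal fluid}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sect{1}Let $M$ be a bounded connected plane domain with smooth boundary, or the periodic channel $(\mathbb R/L\mathbb Z)\times(0,1)$. We consider in $M$ the Euler equations
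\begin{equation}\label{E}
\pa_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,
\end{equation}
with $u$ tangent to $\pa M$. Let $\V$ be the space of smooth divergence-free fields on $\overline M$ tangent to $\pa M$. We write $\|\cdot\|$ for the $L^2$ norm, $H$ for the $L^2$ closure of $\V$, and $P$ for the orthogonal projection onto $H$. Each field in $\V$ generates a global smooth solution [M-P]. We ask where a solution can go if perturbations of arbitrarily small energy are allowed.

There are two evident restrictions. The norm $\|u\|$ is conserved. So is $\Pi u$, where $\Pi$ is the orthogonal projection onto the rigid motions in $\V$, that is, the fields with $\Def u=\frac12(\nabla u+\nabla u^T)=0$. This second integral is the momentum in the channel, and the angular momentum in a disk or a concentric annulus. In all other domains $\Pi=0$.

Arnold's stability theorems [A-K] need the perturbation of vorticity to be small, so they add no restriction here. Shnirelman [S1] asked whether steady flows are unstable when only the velocity perturbation is small in $L^2$, and then treated a weaker problem, with an external force. His main theorem, whose proof is outlined in [S1], joins any two parallel flows in the channel with equal momenta and energies by a force which is arbitrarily small in $L^1(0,T;L^2)$; see also [S2]. He stated the analogue for circular flows in a disk, and announced controllability by a small force on the torus [S3]. For generic domains he conjectured that equality of energies is enough, provided no unknown integral exists.

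Without a force, nonlinear instability is known for linearly unstable flows [G], [L]. Inviscid damping [B-M], read backward in time, gives some shear flows near the Couette flow from which solutions escape to a small distance in $L^2$. Weak solutions are far more flexible [D-S], [S-W], [Ar], but those constructions do not give classical solutions.

\sect{2}Our first result is that no force is needed to travel between parallel flows. A small change of the initial velocity suffices.

\begin{thm}{Theorem 1}
Let $M$ be the channel, and let $U,V\in L^2(0,1)$ satisfy $\int U=\int V$ and $\int U^2=\int V^2$. For every $\ep>0$ there are $T>0$ and a smooth solution $u$ of the homogeneous equations \eqref{E} such that
$$\|u(0)-(U(x_2),0)\|<\ep,\qquad \|u(T)-(V(x_2),0)\|<\ep .$$
\end{thm}

Take $V=2\int U-U$. We see that every nonconstant parallel flow is Lyapunov unstable in $L^2$, including the Couette flow and the flows which are stable in Arnold's sense. Nearby solutions reach distances arbitrarily close to the largest one allowed by momentum and energy.

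Our second result concerns all flows in all domains. A smooth path $w(t)\in\V$ solves the Euler equations with the force
$$\F(w)=\pa_tw+P\dv(w\otimes w)\in\V .$$

\begin{thm}{Definition 1}
The cost $\C(u,v)$ is the infimum of $\int_0^T\|\F(w)\|\,dt$ over all $T>0$ and all smooth paths in $\V$ with $w(0)=u$, $w(T)=v$.
\end{thm}

\begin{thm}{Theorem 2}
For every $M$ and all $u,v\in\V$, steady or not,
$$\C(u,v)^2=\|\Pi u-\Pi v\|^2+\big(\|u-\Pi u\|-\|v-\Pi v\|\big)^2 .$$
In particular, an arbitrarily small smooth force transfers $u$ into $v$ if and only if $\|u\|=\|v\|$ and $\Pi u=\Pi v$.
\end{thm}

This proves the conjecture of [S1] in every smooth bounded domain without rotational symmetry. For example, in a noncircular ellipse any flow can be reversed by an arbitrarily small force.

Theorem 1 is proved in Sections 3--5, and Theorem 2 in Sections 6--8. The two proofs are independent, and each has its own notation. Neither uses the theorems of [S1]. We put $\nabla^\perp=(-\pa_2,\pa_1)$.

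\sect{3}As in [S1], we pass to step profiles, but we choose them in a special way. Take the list
$$0,\ h,\ -h,\ 2h,\ -2h,\ \dots,\ ph,\ -ph,$$
and run through it from end to end and back several times. This gives a sequence $U_0,\dots,U_N$. Put
$$\gamma_j=U_{j-1}-U_j\ne0,\qquad c_j=\tfrac12(U_{j-1}+U_j)\in\{0,h/2\}.$$
We call $j<k$ \emph{partners} if $c_j=c_k$ and no index between them has this value of $c$. No three consecutive $c_j$ are equal, so at most two indices lie between partners. For $0=Y_0<Y_1<\dots<Y_N<Y_{N+1}=1$, let $U_Y$ be the profile equal to $U_j$ on $(Y_j,Y_{j+1})$.

\begin{thm}{Theorem 3}
Theorem 1 holds for any two profiles $U_Y$, $U_{Y'}$ with equal momenta and energies.
\end{thm}

Theorem 3 implies Theorem 1. Indeed, approximate $U$ and $V$ by step functions with values in $h\mathbb Z$, where $1/h$ is an integer. If $p$ and the number of runs are large, both step functions are described by the same sequence $U_0,\dots,U_N$, with two lists of nonnegative widths. Their first two moments differ slightly. Write this difference as the moments of a small signed measure on $\{-1,0,1\}$ with total mass zero. Add the positive part of this measure to one list of widths and the negative part to the other, so that the moments agree. Finally, add the same tiny number to all widths and normalize their sum to $1$. This gives profiles $U_Y,U_{Y'}$ as in Theorem 3, arbitrarily close to $U,V$.

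We have $\int U_Y=U_N+\sum\gamma_jY_j$ and $\int U_Y^2=U_N^2+2\sum\gamma_jc_jY_j$. So the hypothesis of Theorem 3 says that $\sum\gamma_j(Y_j'-Y_j)$ vanishes on each of the two classes $\{c_j=0\}$, $\{c_j=h/2\}$. Hence $Y'-Y$ is a linear combination of the vectors
$$\mathbf v_{jk}=\mathbf e_k/\gamma_k-\mathbf e_j/\gamma_j$$
with $j,k$ partners, where $\mathbf e_j$ is the standard basis. Subdividing the segment $[Y,Y']$, we join $Y$ to $Y'$ by a polygon with edges of the form $\mu\mathbf v_{jk}$, on which all the gaps $Y_{j+1}-Y_j$ exceed some $2\eta>0$.

Without a force we cannot concatenate solutions, so one solution must follow the whole polygon. We shall replace each jump of the profile by a row of small vortices, and add a row of fast vortex pairs. A pair bounces between two partners and carries momentum from one to the other. Its entire itinerary is encoded in its initial direction.

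\sect{4}We need two facts about vortices. Identify points with complex numbers, and let $\Lambda$ be a large integer multiple of $2\pi/L$. We work on the cylinder $\{0<\im z<\Lambda\}/2\pi\mathbb Z$. A solution $u$ there gives the solution $u(\Lambda x,\Lambda t)$ in the channel, and mean squares are unchanged. Put
$$d=e^{-\sqrt\Lambda},\qquad r=d^{100},\qquad K(z)=-\tfrac i2\cot\tfrac z2,\qquad c_*=\tfrac12(U_0+U_N).$$
Constants below do not depend on $\Lambda$.

Add two indices $+,-$, with $\gamma_\pm=\pm1$. Consider the solution with vorticity $\sum2\pi\gamma_j\omega_j$ and mean velocity $U_0$ on the lower wall. Here $\omega_j$ equals $1/(\pi r^2)$ on a patch, initially a disk of radius $r$, and vanishes elsewhere. By Yudovich's theorem [Y], [M-P], this solution is global and unique. For data with uniformly bounded vorticity, the solution in $L^2$ and its flow map depend continuously on the initial velocity in $L^2$.

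The mean velocity on the wall is conserved. While the patches stay at distance of order $\Lambda$ from the walls, the complex conjugate of the velocity is
\begin{equation}\label{BS}
\bar u=c_*+\sum\gamma_jK*\omega_j+O(e^{-c\Lambda}).
\end{equation}
The last term is the harmonic correction due to the walls; its kernel is exponentially small together with its derivatives. Let $z_j(t)$ be the centroid of $\omega_j$.

\begin{thm}{Theorem 4}
Let $\Lambda$ be large. As long as $t\le1/d$ and the centroids stay at distance at least $d^2$ from each other and $\eta\Lambda$ from the walls, each patch lies in $B(z_j,\sqrt r)$, and
\begin{equation}\label{PV}
\dot{\bar z}_j=c_*+\sum_{k\ne j}\gamma_kK(z_j-z_k)+O(d^{10}).
\end{equation}
\end{thm}

Confinement by the energy method goes back to Turkington [T]; for several vortices and long times see Meyer [M]. We give a proof because we need explicit dependence on the separation. Its first step uses the splitting of the kernel due to Yan and Yao [Y-Y].

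{\it Proof.} Fix one patch and drop its index. Let $\omega_B$ be the uniform probability density on a disk $B$ of radius $r$, and put
$$\D=\tfrac12\iint\log|x-y|\,\big(\omega(x)\omega(y)-\omega_B(x)\omega_B(y)\big)\,dx\,dy\ \ge0 .$$

{\it Step 1.} If $\D$ is small, there is a disk $B=B(z',r)$ with
\begin{equation}\label{Riesz}
\|\omega-\omega_B\|_{L^1}\le C\sqrt\D,\qquad \int_{|x-z'|>6r}\omega\le C\D .
\end{equation}
To see this, scale to $r=1$. If $\log t-k(t)$ is nondecreasing, the Riesz rearrangement inequality gives $\iint k(|x-y|)(\omega\otimes\omega-\omega_B\otimes\omega_B)\le2\D$. With $k=\log^+(t/2)$ we find a disk of radius $3$ which carries all the mass except $O(\D)$. Let $\omega'$ be the restriction of $\omega$ to that disk, and let $z'$ be its centroid. With $k=\min(t,6)^2/72$ we get $\int|x-z'|^2\omega'\le\frac12+C\D$. Hence $\int(|x-z'|^2-1)(\omega'-\omega_B)\le C\D$. The integrand is nonnegative. Splitting the integral at $\big||x-z'|^2-1\big|=\sqrt\D$ gives \eqref{Riesz}.

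{\it Step 2.} By a continuity argument we may assume that every patch lies in $B(z_j,\sqrt r)$ and has $\D\le r$, provided we improve both bounds. Near our patch $u=\nabla^\perp(\gamma\log|\cdot|*\omega+\chi)$, with $\chi$ harmonic. In $B(z,2\sqrt r)$ the spatial derivatives of orders $1,2,3$ of $\chi$ and $\chi_t$ are bounded by $A=d^{-11}$. For $\chi_t$ this follows by differentiating \eqref{BS} and symmetrizing the self-induced velocity of each patch, which removes its singularity. Also $\dot z=\int\omega\nabla^\perp\chi$. This gives \eqref{PV}, with error $O(A\sqrt r)$.

By \eqref{Riesz}, $|z-z'|\le Cr\sqrt\D$. If $g$ is harmonic and $|\nabla^2g|\le A$, subtract its affine part at $z$ and use the mean value property on $B$. We obtain
$$\Big|\int g\omega-g(z)\Big|\le CAQ,\qquad Q=r^2\sqrt\D+r\D .$$
The transport equation gives $\frac d{dt}(\gamma\D+\int\chi\omega)=\int\chi_t\omega$. Applying the last estimate to $\chi_t$ and $\nabla^\perp\chi$, we find
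$$\frac d{dt}\Big(\gamma\D+\int\chi\omega-\chi(t,z)\Big)=O(A^2Q).$$
The bracket vanishes at $t=0$, and $t\le A$. Thus $\sup\D\le CA^3\sup Q$. Since $A^3r\to0$, we get $\sqrt\D\le CA^3r^2$.

{\it Step 3.} Let $z+\xi$ be a fluid particle with $\sqrt r/4\le|\xi|\le\sqrt r$. A mass $O(\D)$ of density at most $r^{-2}$ induces a velocity $O(\sqrt\D/r)$. Therefore \eqref{Riesz} gives $\dot\xi=\nabla^\perp G+O(A^3r)$, where
$$G(t,\xi)=\gamma\log|\xi|+\chi(t,z+\xi)-\chi(t,z)-\xi\cdot\nabla\chi(t,z).$$
Here $G_t=O(A^2r)$ and $\nabla G=O(r^{-1/2})$. So $G$ changes along the trajectory by $O(A^4\sqrt r)=o(1)$. Also $G=\gamma\log|\xi|+o(1)$. Hence no particle passes from $|\xi|=\sqrt r/4$ to $|\xi|=\sqrt r/2$. \qed

The second fact concerns three point vortices $z,z_+,z_-$ in the plane, with circulations $2\pi\gamma,2\pi,-2\pi$; their equations are \eqref{PV} with $K=-i/z$ and without the other terms. We use the notation
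$$q=z_+-z_-,\qquad w=\tfrac12(z_++z_-),\qquad e=-iq/|q| .$$
An isolated pair moves with velocity $e/|q|$, so we call $e$ its \emph{heading}. Put
$$a=|z_+-z|^2,\quad b=|z_--z|^2,\quad s=|q|^2,\quad m=|q|\,(w-z)\cdot e .$$
Then $b-a=-2(w-z)\cdot q$ and $4m^2=2(ab+as+bs)-a^2-b^2-s^2$. The equations of motion give
\begin{gather*}
\dot a=2m\Big(\frac1s-\frac1b\Big),\quad \dot b=2m\Big(\frac1s-\frac1a\Big),\quad \dot s=2\gamma m\Big(\frac1a-\frac1b\Big),\\
\dot{\bar q}=\frac{i\gamma q}{(z_+-z)(z_--z)} .
\end{gather*}
So $\ell^2=s(b/a)^\gamma$ and $J=(s+\gamma(b-a))/\ell^2$ are first integrals. Here $\ell$ is the size of the pair at infinity, and $J$ serves as an impact parameter. A reflection reduces the case $\gamma<0$ to $\gamma>0$ without changing $\ell$, $J$, $m$. This scattering problem is well studied, see [A-G-O]; we prove the part that we use.

\begin{thm}{Theorem 5}
Let $\gamma>0$ and $1<J\le2$. If $b\ge s$, then $a<b$. Up to rotation, translation, scaling and time shift, there is exactly one motion with this $J$ and with $a<b$, and it depends continuously on $J$. Along it all distances exceed $c(\gamma)\ell$, $\dot m>0$, and $m$ runs over $\mathbb R$. As $m/\ell^2\to\pm\infty$, we have $|q|/\ell\to1$ and $e$ converges, locally uniformly in $J$. The total rotation $\Theta(J)$ of $e$ is continuous, and $\Theta(J)\to\infty$ as $J\to1$.
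\end{thm}

{\it Proof.} Let $\ell=1$ and $v=a/b$, so that $s=v^\gamma$ and $\gamma(b-a)=J-s$. The equality $a=b$ would force $J=1$. If $a>b$, then $\gamma(a-b)<s-1\le s\log s\le\gamma s(a-b)/b$, so $b<s$.

Now let $a<b$. Then
$$\gamma(b-a)>1-s\ge s\log(1/s)=\gamma s\log(b/a)\ge2\gamma s\,\frac{b-a}{a+b},$$
so $a+b>2s$. The triangle inequality gives $b(1-\sqrt v)^2\le s$, and $b\ge(1-s)/\gamma$. It follows that $v,s,a,b$ are bounded below in terms of $\gamma$. Differentiating the formula for $m^2$, we get
$$2ab\,\dot m=\tfrac12(b-a)^2+\tfrac12(a+b)(a+b-2s)+\gamma(a+b-s)(b-a)>0 .$$
Since $b-a\le2/\gamma$, we have $s\to1$ and $\dot m\to1$ as $b\to\infty$. Thus $\dot m$ is bounded below, uniformly in $J$, outside any neighborhood of the equilateral shape $a=b=s=1$. That shape has $J=1$, so $m$ runs over $\mathbb R$.

At $m=0$ we have $\sqrt b-\sqrt a=\sqrt s$, that is,
$$(J-v^\gamma)(1-\sqrt v)=\gamma v^\gamma(1+\sqrt v).$$
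This equation has one root in $(0,1)$, continuous in $J$ and bounded away from $1$. This proves existence, uniqueness and continuous dependence. Since $m^2\le bs$, we have $|\dot q/q|=\gamma/\sqrt{ab}\le C/(1+m^2)$. This gives the limits of $e$ and the continuity of $\Theta$. It also bounds, uniformly in $J$, the rotation accumulated outside a neighborhood of the equilateral shape.

At the equilateral shape $\frac d{dt}\arg q=\gamma$, and this shape is a rest point of the equations for $a,b,s,m$. For $J$ near $1$ our motion passes through $v=1-\sqrt{J-1}$, where $b=(J-v^\gamma)/(\gamma(1-v))\to1$. So the time spent near the equilateral shape tends to infinity, and so does $\Theta$. \qed

\sect{5}We now prove Theorem 3. The method of nested intervals is borrowed from the symbolic dynamics of near collisions; compare [Bo-M].

Choose $J_0>1$ so that $\Theta(J_0)-\Theta(2)>10$ for each of the values $\gamma=|\gamma_j|$. Then choose a large constant $R$, and finally let $\Lambda$ be large. Constants in the terms $O(1/R)$ do not depend on $R$. From now on $j,k,\nu\in\{1,\dots,N\}$, and all positions are lifted continuously to $\mathbb C$.

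\medskip
{\it The equations.} Put $\zeta_j=z_j-c_jt$. Let $\rho_j$ be the distance from $w$ to $z_j+2\pi\mathbb Z$, and $\rho=\min\rho_j$. Suppose the heights $\im z_j$ are at least $\eta\Lambda$ apart. Since $K\to\mp\frac12$ exponentially as $\im z\to\pm\infty$, \eqref{PV} gives
\begin{equation}\label{mom}
\dot q+\sum\gamma_j\dot\zeta_j=O(d^{10}).
\end{equation}
When $|q|$ is comparable to $d$, it also gives
\begin{equation}\label{far}
\dot\zeta_j=O(d/\rho_j^2)\ \text{ if }\rho_j\ge|q|,\qquad \dot w=e/|q|+O(1+1/\rho)\ \text{ if }\rho\ge|q| .
\end{equation}
The Hamiltonian of \eqref{PV} is $\sum\gamma_\alpha\gamma_\beta\log|2\sin\frac{z_\alpha-z_\beta}2|-c_*\sum\gamma_\alpha\im z_\alpha$, with sums over all pairs and all $N+2$ vortices. Under the hypotheses of Theorem 4 it changes by $O(d^7)$. Evaluating it at times when $\rho\ge1$ and $|q|=O(d)$, we get
\begin{equation}\label{ham}
\log|q|+\sum\gamma_jc_j\im\zeta_j=\text{const}+O(d).
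\end{equation}

\medskip
{\it The itinerary.} This is a sequence $j_0,\dots,j_n$ together with diagonal directions $e_l\in\{(\pm1\pm i)/\sqrt2\}$. Flight $l$ goes from row $j_l$ to row $j_{l+1}$ in direction approximately $e_l$. To the edge $\mu\mathbf v_{jk}$ of the polygon we assign $\lfloor\sqrt2|\mu|\Lambda/d\rfloor$ \emph{ordinary} flights back and forth between $j$ and $k$. Their direction is $(\operatorname{sgn}\mu+i)/\sqrt2$ upward and the opposite one downward. At the start, and between edges, we insert a bounded number of \emph{transfer} flights between neighboring rows. Thus $n=O(\Lambda/d)$. The last direction $e_n$ is arbitrary.

The initial data depend on $\sigma\in I_0=[-\frac1{10},\frac1{10}]$:
$$z_j=i\Lambda Y_j,\qquad e=e_0\exp(i\sigma),\qquad q=ide,\qquad w=z_{j_0}+e/|\im e| .$$
Put $t_0=0$. Let $k=j_{l+1}$. We say that flight $l$ is \emph{regular} if the motion on $[t_l,t_{l+1}]$ has three parts.

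(i) {\it Approach.} The point $w$ travels until its vertical distance from $z_k$ is $Rd$. During this time $d/2\le|q|\le2d$, the angle between $e$ and $e_l$ is at most $\frac12$, and $\rho_\nu\ge\eta/2$ for $\nu\ne k$. At the beginning $e=e_l+O(1/\Lambda)$.

(ii) {\it Collision.} For a time $O(d^2)$, the distances between $z_+$, $z_-$ and one copy of $z_k$ are comparable to $d$.

(iii) {\it Departure.} The vertical distance from $w$ to $z_k$ increases from a value at least $Rd$ to $1$. During this time $d/2\le|q|\le2d$, and the angle between $e$ and $e_{l+1}$ is at most $\frac12$.

A continuous function on an interval \emph{sweeps} an arc or a segment if it maps the interval onto it, taking the ends to the two ends. We construct compact intervals $I_0\supset I_1\supset\dots\supset I_n$ with the following property.

{\sl For $\sigma\in I_l$ the first $l$ flights are regular, and the copies of the vortices which are hit do not depend on $\sigma$. The time $t_l$ is continuous in $\sigma$, and $e(t_l)$ sweeps the arc of half-width $\frac1{10}$ about $e_l$.}

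\medskip
{\it Estimates for regular flights.} In parts (i) and (iii) the vertical speed of $w$ is at least $c/d$. Integrate \eqref{mom} and \eqref{far} with the height as variable. We find that each $\zeta_\nu$ with $\nu\ne k$ changes by $O(d^2)$ during the flight. At vertical distance $y$ from $z_k$, the vector $q$ differs by $O(d^2+d^2/y)$ from $q(t_l)$ in part (i), and from $q(t_{l+1})$ in part (iii).

Set $\hat\zeta(l)=\zeta(t_l)+q(t_l)\mathbf e_{j_l}/\gamma_{j_l}\in\mathbb C^N$. By \eqref{mom}, which holds during the collision too,
\begin{equation}\label{rec}
\hat\zeta(l+1)-\hat\zeta(l)=q(t_l)\,\mathbf v_{j_lj_{l+1}}+O(d^2).
\end{equation}
Partners have equal $c_j$. So $\sum\gamma_jc_j\hat\zeta_j$ changes by $O(d^2)$ in an ordinary flight and by $O(d)$ in a transfer flight. By \eqref{ham},
\begin{equation}\label{size}
|q(t_l)|=d\,(1+O(\Lambda d)).
\end{equation}
Hence $\im q(t_l)=d\operatorname{Re}e_l+O(d/\Lambda)$. Summing \eqref{rec}, we see that {\it the heights $\im z_j$ follow $\Lambda$ times our polygon, with error $O(1)$.} In particular the rows stay separated from each other and from the walls. Also $t_l=O(\Lambda^2)$. Thus Theorem 4 and \eqref{mom}--\eqref{ham} remain applicable.

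Next we show that the state hardly depends on $\sigma$. Let $\tau_l$ be the time between the collisions with rows $j_l$ and $j_{l+1}$. Let $D_l$ be the vector joining the two copies concerned, at time $t_l$. Between these collisions, $w$ deviates from uniform motion with velocity $e(t_l)/|q(t_l)|$ by
\begin{equation}\label{line}
O(\Lambda d+d\log(1/d))=O(\Lambda d).
\end{equation}
The rows also move by $O(\Lambda d)$ in this time. With \eqref{size} this gives
$$q(t_l)=id\,D_l/|D_l|+O(\Lambda d^2),\qquad \tau_l=d|D_l|+O(\Lambda^2d^2).$$
In an ordinary flight $D_l=\hat\zeta_{j_{l+1}}(l)-\hat\zeta_{j_l}(l)+O(d)$ plus a fixed multiple of $2\pi$. The time does not enter, because partners have equal $c_j$. Moreover $|D_l|\ge\eta\Lambda$.

Let $\delta_l$ be the distance between the values of $\hat\zeta(l)$ for two parameters in the last interval constructed. By \eqref{rec},
$$\delta_{l+1}\le(1+Cd/\Lambda)\delta_l+C\Lambda d^2$$
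for ordinary flights, and $\delta_{l+1}\le\delta_l+Cd$ for transfer flights. Since $\delta_0=O(d)$ and $n=O(\Lambda/d)$, we get $\delta_l=O(\Lambda^2d)$. Summing the flight times, we conclude that
\begin{equation}\label{osc}
t_l\text{ and all }z_j(t_l)\text{ vary by }O(\Lambda^3d)\text{ on }I_l .
\end{equation}

\medskip
{\it The induction step.} Let $I_l$ be given. Put $k=j_{l+1}$, and let $Z$ be the copy of $z_{j_l}$ just left.

First we choose the target. Fix one $\sigma\in I_l$ and the time $t_l$. Consider the four copies of $z_k$ nearest to the ray from $Z$ in direction $e_l$, and the segments from $Z$ to them. They cross at most two other rows. These lie at relative heights $\lambda\in[\eta,1-\eta]$, which differ by at least $\eta$. Say that a row blocks a segment if the crossing point is within $\eta$ of one of its vortices. Passing to the next segment moves the crossing point by $2\pi\lambda$, so a row cannot block two consecutive segments. If all four were blocked, each of the two rows would block two alternate ones. Then both would have $|\lambda-\frac12|\le\eta/2\pi$, which is impossible. Let $[Z,Z']$ be an unblocked segment.

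Pass to a subinterval on which $e(t_l)$ sweeps the arc of half-width $\Lambda^{-2}$ about the direction of this segment. By \eqref{line}, \eqref{osc} and a continuity argument, $w$ stays within $O(1/\Lambda)$ of the segment until its vertical distance from $z_k$ is $Rd$. Meanwhile $q/d$ changes by $O(1/R)$. So (i) holds.

At the end of (i), for the two endpoint parameters, $\operatorname{Re}(w-Z')$ has opposite signs and absolute value at least $c/\Lambda$. Since $b-a=-2(w-Z')\cdot q$, the quantity $J$ of the triple $Z',z_+,z_-$ is then very large, with opposite signs. Pass to a subinterval on which $J$ sweeps $[J_0,2]$. On it $(w-Z')\cdot q=O(d^2)$. So $|w-Z'|$ is comparable to $Rd$, $m\le-cRd^2$, and $\ell=d(1+O(1/R))$.

Rescale lengths by $d$ and time by $d^2$. The triple then obeys the planar three-vortex equations with error $O(d)$, and starts in a compact set of the states described in Theorem 5. Follow it until $m=10Rd^2$ in the original units. By continuous dependence, (ii) holds. At the end, $w-Z'$ is a positive multiple of $e$ up to $O(d)$, and
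$$|q|=d(1+o(1)),\qquad \arg e=\arg e_l+\operatorname{sgn}(\gamma_k)\,\Theta(J)+o(1).$$
Here $o(1)$ is small when $R$, and then $\Lambda$, are large. Thus $\arg e$ varies by more than $9$ on our interval. Pass to a subinterval on which $e$ sweeps the arc of half-width $\frac15$ about $e_{l+1}$.

Now the pair moves away from the row, and $q/d$ changes by $O(1/R)$. So (iii) holds, and $e(t_{l+1})$ sweeps the required arc on some subinterval $I_{l+1}$. Each stopping time was defined by a transversal crossing, so it is continuous in $\sigma$. The constants obtained in (i)--(iii) do not depend on $l$. This completes the induction.

\medskip
{\it Conclusion.} Take $\sigma\in I_n$. The heights of the rows are $\Lambda Y_j$ at $t=0$ and $\Lambda Y_j'+O(1)$ at $t=t_n$. Splitting the kernel at $|z|=r$ and using Young's inequality, we find
$$\big\|K*\omega_j+\tfrac12\operatorname{sgn}\im(\cdot-z_j)\big\|_{L^2}^2\le C\log(1/r)\le C\sqrt\Lambda$$
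for each of the $N+2$ patches. The area of the cylinder is $2\pi\Lambda$. So by \eqref{BS}, the mean square distance from the required step profile is $O(\Lambda^{-1/2})$ at both times. Fix $\Lambda$ large and return to the channel. Finally, mollify the initial vorticity. By the continuous dependence quoted in Section 4, the resulting smooth solution is as close as we wish to the patch solution at both times. Theorems 3 and 1 are proved. \qed

\sect{6}We turn to Theorem 2. The cost satisfies
\begin{equation}\label{cost}
\C(u,v)\le\|u-v\|,\qquad \C(u,v)\le\C(u,w)+\C(w,v),\qquad \C(u,v)=\C(-v,-u).
\end{equation}
These follow by running quickly along a segment, by rounding off a corner in time, and by reversing time.

Along any path, the point $(\Pi w,\|w-\Pi w\|)$ moves with speed at most $\|\F(w)\|$. This gives the lower bound in Theorem 2. There is a field with the same two integrals as $v$ whose distance from $u$ equals this lower bound. By \eqref{cost}, it remains to prove that $\C(u,v)=0$ when $\Pi u=\Pi v$ and $\|u\|=\|v\|$.

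We shall store energy in short waves, and use their Reynolds stress as a control. The idea of realizing a stress by oscillations comes from convex integration [D-S]. Here the error must be small in $L^1(0,T;L^2)$, so we need a different realization.

A \emph{wave} is a pair $W=(\varphi,\Psi)$. The phase $\varphi:\overline M\to\mathbb R/\mathbb Z$ is smooth and has no critical points. The profile $\Psi(x,\theta)$ is smooth, $1$-periodic in $\theta$, and vanishes near $\pa M$. Put
$$W_n=n^{-1}\nabla^\perp\big[\Psi(x,n\varphi(x))\big]\in\V .$$
We write $\av\cdot$ for the mean in $\theta$. A function $a\in C_c^\infty(M)$, of any sign, is an \emph{amplitude} of $W$ if $a^2=|\nabla\varphi|^2\av{\Psi_\theta^2}$. The standard wave with amplitude $a$ is $W^a=(x_2,a(x)\varsigma(\theta))$, where $\varsigma=\frac{\sqrt2}{2\pi}\sin2\pi\theta$. Define
$$D\big((u,a),(u',a')\big)=\limsup_{n\to\infty}\C(u+W_n^a,\ u'+W_n^{a'}).$$
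This function satisfies the triangle inequality and is at most $\|u-u'\|+\|a-a'\|$. So it extends continuously to pairs in $H\times L^2(M)$. Clearly $D((u,0),(v,0))=\C(u,v)$.

\begin{thm}{Theorem 6}
We have $D((u,a),(u,-a))=0$. Moreover, there is $c_0>0$ with the following property. Let $u(t)\in\V$, a function $e>0$, and a traceless symmetric tensor $S$ be $C^1$ in $t\in[0,T]$ with values in $C^\infty(\overline M)$. Suppose that $S$ vanishes near $\pa M$, $|S|\le c_0e$, and
\begin{equation}\label{heat}
\pa_te+u\cdot\nabla e=-2S:\nabla u .
\end{equation}
Then
$$D\big((u,\sqrt e)|_{t=0},(u,\sqrt e)|_{t=T}\big)\le\int_0^T\|\F(u)+P\dv S\|\,dt .$$
\end{thm}

We deduce Theorem 2 from this in two steps.

\medskip
{\it Step 1: redistribution of the wave energy.} If $\kappa\in\V$ is a rigid motion, $a,a'\ge0$ and $\|a\|=\|a'\|$, then $D((\kappa,a),(\kappa,a'))=0$.

By density we may assume that $e_0=a^2$ and $e_1=a'^2$ are smooth and positive on $\overline M$, and that $e_0-e_1$ has compact support and zero mean. We claim that there is a finite decomposition
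\begin{equation}\label{dec}
e_0-e_1=\sum_jS_j:\nabla v_j .
\end{equation}
Here $v_j=\nabla^\perp\psi_j$, and $S_j$ is the traceless part of $\nabla^\perp\otimes\nabla^\perp\chi_j$, with $\psi_j,\chi_j\in C_c^\infty(M)$. Note that $P\dv S_j=0$.

Since $M$ is connected, $e_0-e_1$ is a finite sum of derivatives $\pa_i\psi$ with $\psi$ supported in small disks. Take $\chi$ equal to $x_2^2/2$ or $x_2^3/6$ on such a disk. Then $S:\nabla v$ equals $-\pa_1\pa_2\psi$ or $-x_2\pa_1\pa_2\psi$. Now use $\pa_1\psi=\pa_1\pa_2(x_2\psi)-x_2\pa_1\pa_2\psi$, and the symmetric identity for $\pa_2\psi$. This proves \eqref{dec}. Rescaling the factors, we make the $S_j$ as small as we like.

For $0\le s\le1$ put $v=\sum\cos(j\mu s)v_j$ and $\tilde S=\sum\cos(j\mu s)S_j$. Let $\tilde e$ solve \eqref{heat} for these data, with $\tilde e(0)=e_0$. As $\mu\to\infty$, the flow of $v$ tends to the identity, and $\tilde e\to(1-s)e_0+se_1$ uniformly. Fix a large $\mu$; then $|\tilde S|\le c_0\tilde e$.

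Let $g_t$ be the flow of $\kappa$. It consists of isometries and is periodic in $t$. Let $T$ be a large multiple of a period, and put
$$u=\kappa+T^{-1}g_{t*}v(t/T),\qquad S=g_{t*}\tilde S(t/T),\qquad e=\tilde e(t/T)\circ g_t^{-1}.$$
These satisfy \eqref{heat} and $P\dv S=0$. The term of order $1/T$ in $\pa_tu+u\cdot\nabla u$ is the Coriolis term, a constant multiple of $(g_{t*}v)^\perp$, and this is a gradient. Hence $\F(u)=O(T^{-2})$. Apply Theorem 6, and let $T\to\infty$ and then $\mu\to\infty$.

\medskip
{\it Step 2: damping.} For $u_0\in H$, let $\bar a\ge0$ be the constant with $\|\bar a\|=\|u_0-\Pi u_0\|$. Then $D((u_0,0),(\Pi u_0,\bar a))=0$.

We let the waves imitate a small viscosity. Let $A\ge1$ be the self-adjoint operator in $H$ defined by the form $2\|\Def u\|^2+\|u\|^2$ on $H\cap H^1$. Thus $A=1-2P\dv\Def$, with the condition that the tangential stress vanishes on $\pa M$. We use Korn's inequality and the regularity theorem for this Stokes problem: $A^{-1}$ maps $H\cap H^k$ into $H^{k+2}$; see [S-S], [C-M-R]. So $A$ has a basis of smooth eigenfunctions, and $\ker(A-1)$ is the space of rigid motions. By interpolation, $\operatorname{Dom}A^\beta\subset H^{2\beta}$, and $P$ maps $H^{2\beta}$ into $\operatorname{Dom}A^\beta$ for $\beta\le\frac12$.

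We may assume that $u_0$ is a finite sum of eigenfunctions. For $0<\nu<1$, consider the Navier--Stokes problem
$$u_t+\nu Au=\nu u-B(u),\qquad B(u)=P\dv(u\otimes u),\qquad u(0)=u_0 .$$
By contraction it has a local solution, continuous in $\operatorname{Dom}A^{5/4}\subset C^{1,1/2}$. We bound it with constants independent of $t$ and $\nu$.

The norm $\|u\|$ does not increase. On $\pa M$ the vorticity equals $\pm2$ times the curvature times the tangential velocity. As in [C-M-R], the maximum principle gives $\sup|\omega|\le C+C\sup|u|$. We also have $\|u\|_{W^{1,p}}\le C_p(\|\omega\|_\infty+\|u\|)$, and therefore $\|u\|_\infty\le\delta\|\omega\|_\infty+C_\delta\|u\|$ for every $\delta>0$. Hence $\|u\|_{W^{1,p}}\le C_p$ for all $p<\infty$, and $\|B(u)\|\le C$. Duhamel's formula gives
$$\sup\|A^{\beta+3/4}u\|\le C+C\nu^{-1}\sup\|A^\beta(\nu u-B(u))\| .$$
Use it for $\beta=0,\frac14,\frac12$ in turn. Since $H^{3/2}$ and $H^2$ are algebras, we get $\|A^{5/4}u\|\le C\nu^{-7}$. So the solution is global. Interpolation between $C^{1,1/2}$ and $W^{1,p}$, with $p$ large, gives
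\begin{equation}\label{lip}
\|\nabla u\|_\infty\le C\nu^{-1/2}.
\end{equation}
Finally, $\Pi u$ is constant and $\frac d{dt}\|u\|^2=-4\nu\|\Def u\|^2$. By the spectral gap of $A$, $u(t)\to\Pi u_0$.

Given $\ep>0$, use \eqref{lip} to fix $\nu$ so that $S=-2\nu\Def u$ satisfies $|S|\le c_0\ep/2$. Then fix $T$ with $\|u(T)-\Pi u_0\|<\ep$. We have $\F(u)+P\dv S=0$. Two modifications make Theorem 6 applicable, and each creates an arbitrarily small error in this equation.

First, replace $u$ by its projection onto sufficiently many eigenfunctions, and redefine $S$ accordingly. These projections converge in $C([0,T];H^{5/2})$.

Second, replace $S$ by $\chi_hS$, where $0\le\chi_h\le1$ cuts off a boundary layer of width $h$ and $|\nabla\chi_h|\le C/h$. On $\pa M$ the normal $\mathbf n$ is an eigenvector of $S$; extend its eigenvalue to a smooth function $\lambda$. Take $\chi_h$ to be a function of the distance to $\pa M$. Then $(S-\lambda I)\nabla\chi_h$ is bounded, and so
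$$P\dv(\chi_hS)=P\dv\big(\chi_h(S-\lambda I)\big)\to P\dv S\quad\text{in }L^2 .$$

Now solve \eqref{heat} with $e(0)=\ep$. Its right side is $4\nu\chi_h|\Def u|^2\ge0$. So $e\ge\ep$, and the bound $|\chi_hS|\le c_0e$ holds. Also $\int e(T)$ is arbitrarily close to $\ep|M|+\|u_0\|^2-\|u(T)\|^2$, which tends to $\|\bar a\|^2$ as $\ep\to0$. Theorem 6 and Step 1 finish Step 2.

\medskip
If $u$ and $v$ have equal norms and $\Pi u=\Pi v=\kappa$, consider the chain
$$(u,0)\to(\kappa,\bar a)\to(\kappa,-\bar a)\to(v,0).$$
The first link has $D=0$ by Step 2, and the second by Theorem 6. The third is the time reversal of Step 2 for $-v$. So $\C(u,v)=0$. It remains to prove Theorem 6.

\sect{7}We begin with the force needed to sustain a wave. Let $u(t)\in\V$ and let $W=(\varphi,\Psi)$ depend smoothly on time, with $D_t\varphi=0$, where $D_t=\pa_t+u\cdot\nabla$. Put $b=\nabla^\perp\varphi$, $q=\Psi_\theta$, and
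$$Q=D_t(q|b|^2)+\tfrac12\,b\cdot\nabla(q^2|b|^2)-|b|^2(b\cdot\nabla\Psi)\,q_\theta ,$$
with derivatives in $x,t$ taken at fixed $\theta$. Then $\|\F(u+W_n)\|$ is bounded uniformly in $n$ and $t$, and
\begin{equation}\label{WKB}
\limsup_{n\to\infty}\|\F(u+W_n)\|\le\big\|\F(u)+P\dv(\av{q^2}\,b\otimes b)\big\|+\Big\|\frac{Q-\av Q}{|b|}\Big\|_{L^2(dx\,d\theta)} .
\end{equation}
The same holds on a flat torus.

Indeed, $W_n=qb+n^{-1}\nabla^\perp\Psi$. So, up to $O(1/n)$, the field $D_tW_n+W_n\cdot\nabla u+W_n\cdot\nabla W_n$ is the value at $\theta=n\varphi$ of
$$N=D_t(qb)+q\,b\cdot\nabla u+q\,b\cdot\nabla(qb)-(b\cdot\nabla\Psi)\,q_\theta\,b .$$
Integration by parts in $\theta$ gives $\av N=\dv(\av{q^2}b\otimes b)$. Since $D_tb=b\cdot\nabla u$, we have $N\cdot b=Q$. The component of $N-\av N$ along $\nabla\varphi$ has the form $p_\theta\nabla\varphi$ with $p$ periodic, so it is a gradient up to $O(1/n)$. The norm of the component along $b$ converges to the last term of \eqref{WKB}.

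\medskip
The main step is to turn a parallel flow on a torus into a transversal one. Let $k,k'\in\mathbb R^2$ be independent. Consider the flat torus on which $k\cdot x$ and $k'\cdot x$ are coordinates modulo $1$, with normalized measure. Fix $F\in C_c^\infty(-\frac12,\frac12)$ with $\int F'^2=1$. Let $F_\delta$ be the $1$-periodic function equal to $\sqrt\delta\,F(\theta/\delta)$ for $|\theta|\le\frac12$. For real $a\ne0$, the field
$$J^{m,\delta}=a\,\frac{k'^\perp}{|k'|}\,F_\delta'(mk'\cdot x)$$
is a family of thin parallel jets, with norm $|a|$.

\begin{thm}{Theorem 7}
Let $U=k^\perp f(k\cdot x)$ be smooth, with zero mean and $\|U\|=|a|$. There are $C,T_0$, locally bounded as functions of $k,k'$ and $0\neq f\in C^1$, with the following property. Let $T\ge T_0$ and $\eta>0$. For all small $\delta$, and then all large $m$, there is a smooth path $v$ of divergence-free fields with zero mean such that
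$$\|v(0)-J^{m,\delta}\|+\|v(T)-U\|<CT^{-1/8},\qquad\int_0^T\|\F(v)\|^2dt<\eta .$$
\end{thm}

The jets buckle, and give their energy to the shear which stretches them, as in the Orr mechanism [O]. Following the idea of [S1], we find the motion by minimizing an action.

{\it Proof.} Choose orthogonal coordinates $(x,y)$ in which $U=(U(y),0)$ and $k'=\kappa(1,-s)$. Integrals in $y$ are averages over the period. The jets will lie on translates of the curve $x=sy+Z(t,y)$. Put
\begin{gather*}
g=\sqrt{1+(s+Z_y)^2},\qquad \ell(t)=\int g\,dy\ \ge\ \ell_0=\sqrt{1+s^2},\\
\Phi(\ell)=\tfrac12a^2\,(1-\ell_0^2/\ell^2).
\end{gather*}

{\it Step 1: the curve.} Let $\lambda=\sqrt T$ and $K=\lambda\|U'\|_\infty$. Minimize
$$I(Z)=\int_0^T\big(\tfrac12\|Z_t\|^2+\Phi(\ell)\big)dt$$
over $Z\in H^1$, periodic in $y$, with $Z(0)=0$, $Z(T)=\lambda U$ and $|Z_y|\le K+1$. A minimizing sequence is compact in $C([0,T];L^2)$, the length $\ell$ is lower semicontinuous, and $\Phi$ is increasing. So a minimizer $Z$ exists. The competitor which rests until time $T-\lambda$ and then moves with velocity $U$ gives $I(Z)\le a^2\lambda$.

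Put $\sigma(t)=\Phi'(\ell(t))=a^2\ell_0^2/\ell^3$. Since $\Phi$ is concave, $Z$ also minimizes the strictly convex functional $I_\sigma=\iint(\frac12Z_t^2+\sigma g)$ in the same class. The function $Z^h=Z(t,y+h)-K|h|$ minimizes $I_\sigma$ for its own boundary values, and these lie below those of $Z$. Since
$$I_\sigma(\max(Z,Z^h))+I_\sigma(\min(Z,Z^h))=I_\sigma(Z)+I_\sigma(Z^h),$$
uniqueness gives $Z^h\le Z$. Thus $|Z_y|\le K$, the constraint is inactive, and
\begin{equation}\label{EL}
Z_{tt}+\sigma(t)\,\pa_y\frac{s+Z_y}g=0 .
\end{equation}
This equation is uniformly elliptic, and $\sigma$ does not depend on $y$. Test it with second difference quotients in $y$ of $Z-t\lambda U/T$. We get $Z_{ty},Z_{yy}\in L^2$, and then $Z\in H^2$. In particular, \eqref{EL} gives $\int Z\,dy=0$ and
$$\tfrac12\|Z_t\|^2=\Phi(\ell)+\tfrac12\|Z_t(0)\|^2 .$$
Hence $\|Z_t(0)\|^2\le2I/T\le2a^2/\lambda$, and $\|Z_t\|^2\le a^2+2a^2/\lambda$.

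Let $t_1$ be the last time when $(Z,U)=\sqrt\lambda$. Since $U$ has zero mean, $(Z,U)\le C\ell$. So $\ell\ge\sqrt\lambda/C$ on $[t_1,T]$. There the integrand of $I$ is at least $2\Phi\ge a^2-C/\lambda$, whence $T-t_1\le\lambda+C$. The average of $(Z_t,U)$ on $[t_1,T]$ is therefore at least $(a^2\lambda-\sqrt\lambda)/(\lambda+C)$. By \eqref{EL}, the derivative of $(Z_t,U)$ on this interval is $O(\sigma)=O(\lambda^{-3/2})$. It follows that $(Z_t(T),U)\ge a^2-C\lambda^{-1/2}$. We conclude that
\begin{equation}\label{ends}
\|Z_t(0)\|+\|Z_t(T)-U\|+1/\ell(T)\le C\lambda^{-1/4}.
\end{equation}

Extend $Z-t\lambda U/T$ by odd reflection in $t$, and mollify it. This approximates $Z$ in $H^2$ and keeps its end values and zero mean. So we may assume that $Z$ is smooth, that \eqref{ends} holds, and that the left side of \eqref{EL}, with $\ell,\sigma$ recomputed, is as small as we like in $L^2(dt\,dy)$.

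\medskip
{\it Step 2: the jets.} Put $\rho=g/\ell$. Since $\int\rho\,dy=1$, there is a smooth periodic $\beta$ with $\beta_y=-\rho_t$. Let $G\in C_c^\infty(\mathbb R)$ satisfy $G(z)=z$ near the support of $F$. Take $u=(Z_t,0)$ and the wave
\begin{gather*}
\varphi=\kappa(x-sy-Z),\qquad \Psi=\kappa^{-1}\big(\sqrt\delta\,\alpha F(z)+\delta\beta G(z)\big),\\
z=\frac\theta{\delta\rho},\qquad \alpha=\frac{a\ell_0\operatorname{sgn}\kappa}{\ell^2},
\end{gather*}
for $|\theta|\le\frac12$, extended periodically. The factors $\kappa$ and $\kappa^{-1}$ cancel on the right side of \eqref{WKB}, so we compute with $\kappa=1$.

Then $b=(s+Z_y,1)$. The speed in the jet is $w=gq=\ell(\delta^{-1/2}\alpha F'+\beta G')$, and
$$Q=\pa_t(gw)+g(\Psi_\theta w_y-\Psi_yw_\theta).$$
Compute the Jacobian in the variables $(y,z)$, and use that $\ell^2\alpha$ is constant. We get
$$Q=\delta^{-1/2}\ell^2\alpha\,(\rho_t+\beta_y)(F'-zF'')+O(1)=O(1).$$
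Since $Q$ is supported where $\theta=O(\delta)$, the last term of \eqref{WKB} is $O(\sqrt\delta)$.

Next, $\av{q^2}=\alpha^2/\rho+O(\sqrt\delta)=\sigma/g+O(\sqrt\delta)$ in $C^1$. The vertical part of $\dv(\av{q^2}b\otimes b)$ is a gradient. So the first term on the right of \eqref{WKB} is the norm of the left side of \eqref{EL}, up to $O(\sqrt\delta)$. Hence $v=u+W_m$ satisfies the required bound on the force for small $\delta$ and large $m$.

At $t=0$ we have $\rho=1$, and so $\|W_m-J^{m,\delta}\|=O(\sqrt\delta)$. At $t=T$ we have $\lim_m\|W_m\|=|a|\ell_0/\ell(T)+O(\sqrt\delta)$. Now use \eqref{ends}. \qed

\sect{8}On the scale of the wavelength, the process of Theorem 7 takes a time $O(1/n)$. So it changes the direction of a wave before the mean flow can react. For a fixed $u\in\V$, put
$$\Delta(W',W)=\limsup_{n\to\infty}\C(u+W_n',\,u+W_n).$$

\begin{thm}{Theorem 8}
Let $\nabla\varphi$ and $\nabla\varphi'$ be independent at every point. Suppose that two waves have a common amplitude $a$, and that each has phase $\varphi$ or $\varphi'$. Then $\Delta$ vanishes on this pair.
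\end{thm}

{\it Proof.} Let $W=(\varphi,\Psi)$ have amplitude $a$. Let $J^{m,\delta}$ now denote the wave with phase $\varphi'$ and profile $a\,F_\delta(m\theta)/(m|\nabla\varphi'|)$. We claim that
\begin{equation}\label{sw}
\lim_{\delta\to0}\ \limsup_{m\to\infty}\Delta(J^{m,\delta},W)=0 .
\end{equation}

Given $\ep>0$, take a compact set $E\subset\{a\ne0\}$ with $\|a\|_{L^2(M\setminus E)}<\ep$. At $x\in E$ apply Theorem 7, with $k=\nabla\varphi(x)$, $k'=\nabla\varphi'(x)$ and $f=\Psi_\theta(x,\cdot)$. We can fix one $T$ which makes the errors at the ends less than $\ep$ for all $x\in E$. Take $\eta=\ep^2/T$. Describe the resulting path by a stream function $\Xi$ and a pressure $p$, both functions of $(\tau,\theta,\theta')$. With $\pa=k\pa_\theta+k'\pa_{\theta'}$, the velocity and the force are
$$v=\pa^\perp\Xi,\qquad \mathbf f=v_\tau+(v\cdot\pa)v+\pa p .$$

The inequalities of Theorem 7 are strict, so the same $\Xi,p$ serve for all nearby $x$. Thus, for given $m,\delta$, the set of points at which suitable $\Xi,p$ exist is open. By Fatou's lemma, applied in $m$ and then in $\delta$, this set misses an arbitrarily small part of $E$ when $\delta$ is small and $m$ is then large. Cover most of it by finitely many disjoint closed disks, with one pair $\Xi,p$ on each. Multiply these pairs by cutoffs in $x$ which equal $1$ on all but a sufficiently small part of each disk. We obtain smooth $\Xi,p$, compactly supported in $x$. Their errors at the two ends are at most $C\ep$ in $L^2(dx\,d\theta\,d\theta')$, and $\int_0^T\|\mathbf f\|^2d\tau\le C\ep^2/T$ in the same norm. Here $C$ depends only on $M$.

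For $0\le\tau=nt\le T$, put
\begin{gather*}
w=n^{-1}\nabla^\perp\big[\Xi(\tau,x,\theta_n,\theta_n')\big],\\
\theta_n=n\varphi-(\tau-T)\,u\cdot\nabla\varphi,\qquad \theta_n'=n\varphi'-\tau\,u\cdot\nabla\varphi' .
\end{gather*}
Then $D_t\theta_n$ and $D_t\theta_n'$ are $O(1)$. Therefore $\F(u+w)=nP[\mathbf f(\tau,x,\theta_n,\theta_n')]+O(1)$. The pair $(\theta_n,\theta_n')$ equidistributes as $n\to\infty$, because the two gradients are independent. So the limiting cost of this path is at most $\int_0^T\|\mathbf f\|\,d\tau\le C\ep$. We have $\theta_n'=n\varphi'$ at $\tau=0$, and $\theta_n=n\varphi$ at $\tau=T$. So the path starts within $C\ep+o(1)$ of $u+J_n^{m,\delta}$ and ends within $C\ep+o(1)$ of $u+W_n$. This proves \eqref{sw}.

Apply \eqref{sw} to $-u,-W,-a$ and reverse time. We get the same statement for $\Delta(W,J^{m,\delta})$. The wave $J^{m,\delta}$ depends only on $a$ and $\varphi'$. Hence $\Delta=0$ for any two waves with phase $\varphi$ and amplitude $a$. By symmetry the same is true for the phase $\varphi'$. Since $J^{m,\delta}$ is a wave with phase $\varphi'$ and amplitude $a$, \eqref{sw} and its reverse settle the mixed case. \qed

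{\it Proof of Theorem 6.} The first assertion is a case of Theorem 8.

Let $\xi$ be a smooth unit vector field on $\overline M$ with $\xi_2>0$. For $u\in\V$ and $a\in C_c^\infty(M)$, put
$$\dot u=-P\dv(u\otimes u+a^2\xi\otimes\xi),\qquad \dot a=-u\cdot\nabla a-a\,(\xi\otimes\xi):\nabla u .$$
We claim that for small $\tau>0$
\begin{equation}\label{step}
D\big((u,a),(u+\tau\dot u,a+\tau\dot a)\big)\le C\tau^2 ,
\end{equation}
uniformly for $u,a,\xi,1/\xi_2$ in bounded subsets of $C^\infty$.

Extend $\xi_1/\xi_2$ to a bounded smooth function on the plane or cylinder. Solve $\xi\cdot\nabla\varphi=0$ with $\varphi=x_1/L$ on the line $x_2=0$; for a bounded domain take $L=1$. This gives a phase with $\pa_1\varphi>0$ and $b=|b|\xi$. Transport it by $u+t\dot u$. For small $t$ it remains transversal to the phase $x_2$. Define $A(t,x)$ by $A(0)=a/|b|$ and $D_t(A|b|^2)=0$, and take
$$\Psi=A\,\big(\varsigma(\theta)+t\Psi_1(x,\theta)\big).$$

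At $t=0$ we have $Q=A(|b|^2\pa_\theta\Psi_1+Q_1)$. Here $Q_1$ is a combination of $\varsigma'^2$ and $\varsigma\varsigma''$ with smooth coefficients. So there is a pure second harmonic $\Psi_1$ for which $Q=\av Q$ at $t=0$. The right side of \eqref{WKB} is then $O(t)$, and the cost of following this wave for time $\tau$ is $O(\tau^2)$.

At time $\tau$ the wave has the amplitude $A|b|(1+\tau^2\av{(\pa_\theta\Psi_1)^2})^{1/2}$. This equals $a+\tau\dot a+O(\tau^2)$, because $D_t\log|b|=(\xi\otimes\xi):\nabla u$ at $t=0$. By Theorem 8 we pass to standard waves at both ends at no cost. This proves \eqref{step}.

The map $(\vartheta_1,\vartheta_2,\vartheta_3)\mapsto\sum\exp(2i\vartheta_j)$ vanishes at $(\frac\pi6,\frac\pi2,\frac{5\pi}6)$ and is a submersion there. So there is $c_0>0$ such that every traceless symmetric $\Sigma$ with $|\Sigma|\le c_0$ can be written as
$$\Sigma=\tfrac13\sum_{j=1}^3\xi_j\otimes\xi_j-\tfrac12I .$$
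The unit vectors $\xi_j$ depend smoothly on $\Sigma$ and have positive second components.

Given $u,e,S$ as in Theorem 6, let $\Sigma=S/e$. Let $\chi$ be a compactly supported cutoff, transported by $u$ and equal to $1$ on the support of $S$. Put $a=\chi\sqrt e$. Then $a^2\Sigma=S$ and $D_ta=-a\,\Sigma:\nabla u$. Start at $(u,a)(t)$, and apply \eqref{step} with $\xi_1,\xi_2,\xi_3$, each for time $\tau/3$. At cost $O(\tau^2)$ we arrive within $o(\tau)$ of
$$\big(u(t+\tau)-\tau(\F(u)+P\dv S)(t),\ a(t+\tau)\big).$$
Hence $D((u,a)(t),(u,a)(t+\tau))\le\tau\|\F(u)+P\dv S\|+o(\tau)$, uniformly in $t$. Sum over a partition of $[0,T]$, let $\tau\to0$, and then let $\chi\to1$. Theorems 6 and 2 are proved. \qed

\sect{9}Theorem 2 bears on the question in [S1] whether a general domain has an integral resembling angular momentum. Let $G$ be a function on $\V$ which is $1$-Lipschitz in $L^2$ and constant along solutions of \eqref{E}. Comparing forced and free solutions over short time intervals gives $|G(u)-G(v)|\le\C(u,v)$. So $G$ is a function of $\|u\|$ and $\Pi u$.

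The natural common strengthening of Theorems 1 and 2 is not proved here. It would say that in every domain, whenever $\|u\|=\|v\|$ and $\Pi u=\Pi v$, an unforced smooth solution goes from any $L^2$ neighborhood of $u$ to any neighborhood of $v$. Our proof of Theorem 1 uses the translation symmetry of parallel flows to reduce the problem to a fixed number of vortices whose cores carry little energy. We do not know a substitute for this in the general case.

\bigskip
\centerline{LIST OF REFERENCES}
\medskip

[A-G-O] A. Anurag, R. Goodman, E. O'Grady, {\it A new canonical reduction of three-vortex motion and its application to vortex-dipole scattering}, arXiv:2403.10383.

[Ar] V. Armegioiu, {\it A converse to the relative energy inequality for incompressible Euler flows}, arXiv:2612.45491.

[A-K] V. Arnold, B. Khesin, {\it Topological methods in hydrodynamics}, Springer, 1998.

[B-M] J. Bedrossian, N. Masmoudi, {\it Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES {\bf 122} (2015), 195--300.

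[Bo-M] S. Bolotin, R. MacKay, {\it Periodic and chaotic trajectories of the second species for the $n$-centre problem}, Celestial Mech. Dynam. Astronom. {\bf 77} (2000), 49--75.

[C-M-R] T. Clopeau, A. Mikeli\'c, R. Robert, {\it On the vanishing viscosity limit for the 2D incompressible Navier--Stokes equations with the friction type boundary conditions}, Nonlinearity {\bf 11} (1998), 1625--1636.

[D-S] C. De Lellis, L. Sz\'ekelyhidi, {\it On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. {\bf 195} (2010), 225--260.

[G] E. Grenier, {\it On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. {\bf 53} (2000), 1067--1091.

[L] Z. Lin, {\it Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. (2004), no. 41, 2147--2178.

[M-P] C. Marchioro, M. Pulvirenti, {\it Mathematical theory of incompressible nonviscous fluids}, Springer, 1994.

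[M] D. Meyer, {\it Long time confinement of multiple concentrated vortices}, arXiv:2506.01477.

[O] W. Orr, {\it The stability or instability of the steady motions of a perfect liquid and of a viscous liquid, Part I}, Proc. Roy. Irish Acad. A {\bf 27} (1907), 9--68.

[S1] A. Shnirelman, {\it On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1999); arXiv:math/0003233.

[S2] A. Shnirelman, {\it On the $L^2$-instability of fluid flows}, S\'eminaire \'Equations aux d\'eriv\'ees partielles, \'Ecole polytechnique (1999--2000), Exp. 12.

[S3] A. Shnirelman, {\it On the control of fluid flows by small forces}, abstract of a seminar talk, Courant Institute.

[S-S] V. Solonnikov, V. \v S\v cadilov, {\it On a boundary value problem for a stationary system of Navier--Stokes equations}, Proc. Steklov Inst. Math. {\bf 125} (1973), 186--199.

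[S-W] L. Sz\'ekelyhidi, E. Wiedemann, {\it Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. {\bf 206} (2012), 333--366.

[T] B. Turkington, {\it On the evolution of a concentrated vortex in an ideal fluid}, Arch. Ration. Mech. Anal. {\bf 97} (1987), 75--87.

[Y-Y] X. Yan, Y. Yao, {\it Sharp stability for the interaction energy}, arXiv:2008.07502.

[Y] V. Yudovich, {\it Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. {\bf 3} (1963), 1032--1066.

\end{document}
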